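\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fS}{\mathfrak S}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Gr}{\mathrm{Gr}}
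\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\fl}{\mathrm{fl}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\pot}[1]{[\![#1]\!]}
\newcommand{\rpot}[1]{(\!(#1)\!)}

\begin{document}

\title{Scheme-theoretic moduli descriptions of local models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Louren\c{c}o, Richarz, Viehmann, and Wedhorn cut out v-sheaf local models by lattice inclusions in algebraic representations. We prove scheme-theoretic versions of their theorem. In equal characteristic, their moduli problem becomes flat after enlarging the center and restricting scalars, two operations that preserve the local model. This holds for every reductive group, every smooth affine model, and every cocharacter. For minuscule cocharacters one obtains the local model itself, and likewise for Pappas--Zhu local models in mixed characteristic. For tame groups of abelian type and $p>2$, no restriction of scalars is needed at any parahoric level. If the group is left unchanged, flatness can fail. For arbitrary cocharacters, we cut out the local model by lattice inclusions in representations of a jet group.
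\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A local model is constructed as a flat closure, and a flat closure comes with no evident functor of points. To describe it by linear algebra, one has to find conditions that give the correct topological space, and then show that they give the correct scheme structure. For the moduli problems of Rapoport--Zink \cite{RZ96} and their refinements, the second step has been studied one family at a time. See \cite{Gor01,Gor03,PR05} for linear and symplectic groups, \cite{PR09,Smi15,Luo25,Luo26} for ramified unitary groups, and \cite{Yan25,YZZ26} for orthogonal groups.

Louren\c{c}o--Richarz--Viehmann--Wedhorn \cite[Theorem~1.3]{LRVW} carry out the first step uniformly. They bound the poles of a point of the affine Grassmannian in representations of the parahoric group scheme. These bounds define the v-sheaf local model if $G$ is essentially tamely ramified, $G_\der$ is simply connected, and $\pi_1(G)_I$ is torsion-free. Since v-sheaves do not see nilpotents, the scheme structure is left open there.

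The analogous conditions for spherical Schubert varieties are due to Finkelberg--Mirkovi\'c \cite{FM99}. Over $\mathbb C$, they define reduced schemes for $\mathrm{SL}_n$ \cite{KMWY}, but Besson--Hong--Yu \cite{BHY1,BHY2} found non-reduced examples in all types other than $A$ and $C$. So, for a general cocharacter, one can hope for flatness but not for equality with the local model. We address both questions.

\subsection*{The moduli problem}
Let $F$ be a non-archimedean local field with ring of integers $O$, uniformizer $\pi$, and residue field $k$ of characteristic $p$. Let $G$ be a connected reductive $F$-group, and let $\mu$ be a geometric conjugacy class of cocharacters with reflex field $E$. Our objects depend only on the base change of $G$ to the maximal unramified subextension of $E/F$, so we assume that $E/F$ is totally ramified. We consider two cases.
\begin{itemize}
\item[(I)] $F$ has characteristic $p$. We put $\fo=k$, identify $O=k\pot u$, and let $\cG$ be \emph{any} smooth affine $O$-model of $G$.
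\item[(II)] $F$ has characteristic $0$ and $G$ is tamely ramified. We put $\fo=O$, and let $\cG$ be the base change to $O\pot u$ of the group scheme that Pappas--Zhu \cite{PZ13} attach to a parahoric model of $G$.
\end{itemize}
Thus $\cG$ lives over $\fS=\fo\pot u$, which maps to $O$ by $u\mapsto\pi$. The extension $O\subset O_E$ lifts to $\fS\subset\fS_E=\fo\pot v$. Let $\Gr_\cG$ be the Beilinson--Drinfeld Grassmannian over $\fS_E$. The \emph{local model} $M^\loc_{\cG,\mu}$ is the closure in $\Gr_\cG\otimes O_E$ of the Schubert variety of $\mu$ over $E$.

\begin{definition}
For a set $J$ of representations of $\cG_{\fS_E}$, let $M^J_{\cG,\mu}\subset\Gr_\cG$ be the locus of those $g$ with
\[
\underline\xi^{\underline\mu_{\max}(\cV)}\cdot\cV\subset g\cdot\cV\qquad\text{for all }\cV\in J;
\]
see Section~\ref{sec:conditions}. We write $M^\Rep_{\cG,\mu}$ if $J$ consists of all representations.
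\end{definition}

In case (I), this is \cite[Definition~4.2]{LRVW} evaluated on arbitrary rings. In case (II), it is the same definition applied to the Pappas--Zhu group scheme.

\subsection*{Main result}
As in \cite{LRVW}, we allow ourselves to replace $G$ by another group with the same local model. We use two such operations.

First, a \emph{reflex character} is a character $\delta$ of $\cG_{\fS_E}$ that has $\mu$-weight $1$, and whose conjugates under the other embeddings of $\fS_E$ have $\mu$-weight $0$. One exists after replacing $G$ by $G\times\Res_{E/F}\Gm$.

Second, for $n$ prime to $p$, let $\cG_n$ be the Weil restriction of $\cG$ to $\fo\pot{u^n}$, and put $\mu_n=(\mu,0,\ldots,0)$. The Grassmannians of $\cG$ and $\cG_n$ have the same points in $O_E$-algebras in which $\pi$ is nilpotent.

\begin{theorem}\label{thm:main}
Assume that $(\cG,\mu)$ has a reflex character, and let $n$ be sufficiently large and prime to $p$.
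\begin{enumerate}
\item In case \textup{(I)}, the scheme $M^\Rep_{\cG_n,\mu_n}$ is flat over $O_E$. If $G_\der$ is simply connected, its reduced subscheme is $M^\loc_{\cG_n,\mu_n}$, which has the same $\pi$-adic completion as $M^\loc_{\cG,\mu}$.
\item In both cases, if $G_\der$ is simply connected and $\mu$ is minuscule, there is a set $J$ of three representations such that
\[
M^J_{\cG_n,\mu_n}(R)=M^\Rep_{\cG_n,\mu_n}(R)=M^\loc_{\cG,\mu}(R)
\]
for every $O_E$-algebra $R$ in which $\pi$ is nilpotent.
\end{enumerate}
\end{theorem}

Part (1) has no hypothesis on $p$, on the ramification of $G$, or on $\mu$. It includes levels deeper than parahoric, such as those of \cite{Bie22}. Part (2) includes all exceptional types. The three representations are the reflex character, its inverse, and the dual of a truncated regular representation.

\subsection*{Local models of abelian type}
For the groups most relevant to Shimura varieties, one can take $n=1$. Condition~\ref{cond:abelian} below holds whenever $p>2$ and the adjoint pair of $(G,\mu)$ comes from a Shimura datum of abelian type.

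\begin{theorem}\label{thm:abelian}
Assume that $G$ is tamely ramified, $\cG$ is parahoric, $G_\der$ is simply connected, and $\pi_1(G)_I$ is torsion-free. If $(\cG,\mu)$ has a reflex character and satisfies Condition~\ref{cond:abelian}, then
\[
M^J_{\cG,\mu}\otimes O_E=M^\Rep_{\cG,\mu}\otimes O_E=M^\loc_{\cG,\mu}
\]
as schemes, for the set $J$ of five representations given in \eqref{eq:five}.
\end{theorem}

The hypotheses on $G_\der$ and $\pi_1(G)_I$ can be arranged by a central extension \cite[Lemma~2.5]{LRVW}. In general, they do not suffice for flatness. Thus the scheme-theoretic form of \cite[Conjecture~4.5]{LRVW} is false, even for minuscule $\mu$.

\begin{theorem}\label{thm:counter}
Let $p>2$. In each of the cases \textup{(I)} and \textup{(II)}, there is a pair $(\cG,\mu)$ with $G$ tamely ramified, $\cG$ parahoric, $G_\der$ simply connected, $\pi_1(G)_I$ torsion-free, and $\mu$ minuscule, such that $M^\Rep_{\cG,\mu}\otimes O_E$ is not flat.
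\end{theorem}

\subsection*{Arbitrary cocharacters}
Nilpotents in the generic fiber survive both operations above. They can be removed by conditions that also involve derivatives of $g$. A loop $g$ acts on representations of the jet groups of $\cG$ through its Taylor expansion; see Section~\ref{sec:jets}.

\begin{theorem}\label{thm:jets}
Assume that $G_\der$ is simply connected and that $(\cG,\mu)$ has a reflex character $\delta$. In both cases and for every $\mu$, there is a representation $\cQ$ of a jet group of $\cG$ such that $M^\loc_{\cG,\mu}$ is the subscheme of $\Gr_\cG\otimes O_E$ defined by $g\cdot\cQ\subset\cQ$ and the conditions for $\delta^{\pm1}$.
\end{theorem}

Our results have the following limits. The bound on $n$, the order of the jets, and the sizes of the test representations come from noetherian arguments and are not explicit. We prove nothing about the scheme defined by the particular test set $J(\cG,\mu)$ of \cite{LRVW}, and we do not treat wildly ramified groups in mixed characteristic. The pairs in Theorem~\ref{thm:counter} have no reflex character, and we do not know whether $n=1$ always suffices in Theorem~\ref{thm:main}.

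\subsection*{Arcs in monoids and interpolation}
We sketch the proof of Theorem~\ref{thm:main}. The reflex character turns $M^\Rep_{\cG,\mu}$ into a space of arcs in a monoid, a point of view familiar from \cite{BNS16}. A torsion function $P$ on this space satisfies a relation expressing $v^cP$ through finitely many equations of the arc space.

A point of $\cG_n$ consists generically of $n$ points of $\cG$ over $n$ nearby values of $u$. The polynomial interpolating them is an approximate arc: it satisfies the first few arc equations up to a power of $v$ that grows with $n$. Substituting it into the relation, we can divide by $v^c$. This gives a regular function on $\cG_n$ whose pole bound forces $P$ to vanish on the special fiber. The argument is in the spirit of the approximation theorems of Greenberg and Elkik \cite{Gre66,Elk73}, but does not use them.

\section{Notation and preliminaries}

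\subsection{Group theoretic data}
Let $K$ be the fraction field of $\fS$. A \emph{datum} $(\cG,\mu)$ over $\fS$ consists of a smooth affine $\fS$-group scheme $\cG$, with connected fibers if $\fo=O$, and a geometric conjugacy class $\mu$ of cocharacters of $\cG_K$. We require the following.
\begin{itemize}
\item The group $\cG[1/u]$ is reductive and splits over a finite \'etale cover of $\fS[1/u]$.
\item The normalization of $\fS$ in the reflex field $K_E$ of $\mu$ has the form $\fS_E=\fo\pot v$, with $u\in v^e\fS_E^\times$ for some $e$.
\end{itemize}
Cases (I) and (II) give data; for (II) see \cite[Sections~3 and~4]{PZ13}. For a general datum, hypotheses on $G_\der$ refer to $\cG_K$.

Choose a finite Galois extension $\tilde K/K$ containing $K_E$ such that, for the normalization $\tilde\fS$ of $\fS$ in $\tilde K$, the ring $\fS'=\tilde\fS[1/u]$ is \'etale over $\fS[1/u]$ and splits $\cG$. Put $\Gamma=\Gal(\tilde K/K)$ and $\Gamma_E=\Gal(\tilde K/K_E)$. The letter $\iota$ runs through the $\fS$-embeddings $\fS_E\to\tilde\fS$, and the inclusion is listed first. Representations are on finite projective modules.

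\begin{lemma}\label{lem:lattices}
Let $A$ be a regular local ring of dimension at most $2$ with fraction field $L$. Let $\cH$ be a smooth affine $A$-group scheme with connected generic fiber.
\begin{enumerate}
\item For $0\neq a\in A$, every representation of $\cH$ over $A[1/a]$ extends to a representation over $A$.
\item Let $W\subset L[\cH]$ be a finite-dimensional subspace stable under left and right translation. Then $W\cap A[\cH]$ is a representation under right translation, and it equals the span of its own matrix coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
Finite reflexive $A$-modules are free. For (1), take the reflexive hull of a finite $A[\cH]$-subcomodule containing a set of generators.

In (2), restriction to a sufficiently large infinitesimal neighborhood of the unit section is injective on $W$. Hence $W\cap A[\cH]$ is finite; compare \cite[Proposition~5.1]{LRVW}. It is saturated in the flat module $A[\cH]$, so it is a reflexive subcomodule. Its matrix coefficients lie in $W$ and in $A[\cH]$. They span it because $f(h)=(h\cdot f)(1)$.
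\end{proof}

\subsection{Affine Grassmannians and lattice conditions}\label{sec:conditions}
For an $\fS_E$-algebra $R$, we write $a\mapsto\bar a$ for the structure map. We make $R\pot\xi$ an $\fS$-algebra by the Taylor expansion $a(u)\mapsto a(\bar u+\xi)$, and put
\[
L\cG(R)=\cG(R\rpot\xi),\qquad L^+\cG(R)=\cG(R\pot\xi).
\]
The \'etale quotient $\Gr_\cG=L\cG/L^+\cG$ is an ind-scheme. It admits a quasi-compact immersion into $\Gr_{\GL(\cV)}$ for a suitable faithful representation $\cV$. It is ind-projective in case (II), and in case (I) for tame parahoric $\cG$. See \cite{PR08} and \cite[Sections~6 and~11]{PZ13}.

Put $D(R)=\fS_E\otimes_\fS R\pot\xi$ and $\xi_E=v-\bar v$. Unbarred letters refer to the first tensor factor, and we always use this factor to extend scalars of representations. We have $D(\fS_E)=\fo\pot{\bar v,v}$. From this universal case one reads off
\begin{equation}\label{eq:xi}
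D(R)/\xi_E^l=R[\xi_E]/\xi_E^l,\qquad \Nm(\xi_E)\in\xi R\pot\xi^\times,\qquad \prod_\iota(v-\overline{\iota v})\in\xi D(R)^\times ,
\end{equation}
where $\Nm$ is the norm from $D(R)$ to $R\pot\xi$. For a $\Gamma_E$-invariant tuple of integers $\underline m=(m_\iota)$, put
\[
\underline\xi^{\underline m}=\prod_\iota(v-\overline{\iota v})^{m_\iota}\in D(R)[1/\xi]^\times .
\]
These products make sense after grouping the factors into $\Gamma_E$-orbits. A matrix is \emph{integral} if its entries lie in $D(R)$.

Let $\mu_{\max}(W)$ be the largest weight of $\mu$ on a representation $W$. For a representation $(\rho,\cV)$ of $\cG_{\fS_E}$, put $\cV_\iota=\cV\otimes_\iota\fS'$ and $\underline\mu_{\max}(\cV)=(\mu_{\max}(\cV_\iota))_\iota$. The \emph{condition for $\cV$} on $g\in L\cG(R)$ is
\begin{equation}\label{eq:condition}
\underline\xi^{\underline\mu_{\max}(\cV)}\rho(g)^{-1}\ \text{ is integral.}
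\end{equation}
The conditions for $\cV\in J$ define the closed $L^+\cG$-stable sub-ind-scheme $M^J=M^J_{\cG,\mu}$. The faithful representation above and its dual show that $M^\Rep$ is a scheme of finite type over $\fS_E$. By noetherianity, finitely many conditions suffice to define it.

Let $M^\fl\subset M^\Rep$ be defined by the ideal of $\bar v$-power torsion. Let $M\subset\Gr_\cG$ be the closure of the Schubert variety of $\mu$ over $K_E$. In case (I), one has $M=M^\loc$.

\subsection{The reductive locus}
If $R$ is an $\fS'$-algebra, then by \'etaleness $R\pot\xi$ has a unique $\fS'$-algebra structure that lifts the given one on $R$ and extends its $\fS$-algebra structure.

\begin{lemma}\label{lem:away}
Let $R$ be an $\fS'$-algebra. Then $g\in L\cG(R)$ lies over $M^\Rep$ if and only if $\xi^{\mu_{\max}(W)}g^{-1}$ acts integrally on $W\otimes_{\fS'}R\pot\xi$ for every representation $W$ of $\cG_{\fS'}$. In particular, $M\subset M^\fl\subset M^\Rep$.
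\end{lemma}

\begin{proof}
We have $D(R)=\prod_\iota R\pot\xi$. In the factor $\iota$, the element $v-\overline{\iota'v}$ is a unit for $\iota'\neq\iota$. By \eqref{eq:xi}, it is a unit multiple of $\xi$ for $\iota'=\iota$. So \eqref{eq:condition} is the stated condition for all the $\cV_\iota$.

Conversely, regard $W$ as a representation over $\fS_E[1/u]$, and extend it to a representation $\cV$ over $\fS_E$ by Lemma~\ref{lem:lattices}. Then $\cV\otimes\fS'=\bigoplus_{\sigma\in\Gamma_E}{}^\sigma W$ has the same maximal weight as $W$, because $\Gamma_E$ fixes $\mu$. So the condition for $\cV$ implies the one for $W$. The last assertion holds because the orbit of $\xi^\mu$ satisfies these conditions.
\end{proof}

\begin{lemma}\label{lem:fibers}
Assume that $G_\der$ is simply connected. Then every geometric fiber of $M^\Rep$ over $\fS_E[1/u]$ has the Schubert variety of $\mu$ as its reduced subscheme. If $\mu$ is minuscule, then $M^\Rep[1/u]=M[1/u]$ is the orbit of $\xi^\mu$, and $M^\fl=M$.
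\end{lemma}

\begin{proof}
Consider a geometric point of $\Spec\fS'$ with field $\kappa$, and take $\mu$ dominant. The fiber is a union of orbits and contains $\xi^\mu$. Suppose it contains $\xi^\nu$ with $\nu$ dominant. Applying Lemma~\ref{lem:away} to the Weyl modules gives $\langle\chi,\mu-\nu\rangle\geq0$ for all dominant $\chi$. Hence $\nu\leq\mu$ by \cite[Lemma~3.7]{LRVW}. This proves the first claim.

We now bound the tangent space at $\xi^\mu$, by a computation of the kind used in \cite[Section~4.2]{KPZ}. Let $\xi^\mu(1+\epsilon Y)$ be a tangent vector, where $Y=H+\sum_\alpha y_\alpha X_\alpha$ is the root decomposition over $\kappa\rpot\xi$. Let $\eta$ be antidominant, and let $e_\eta$ be the lowest weight vector of the Weyl module of lowest weight $\eta$. The condition for the dual module says that $\xi^{-\langle\eta,\mu\rangle}\xi^\mu Y$ acts integrally.

Applying this operator to $e_\eta$ shows that $d\eta(H)$ is integral. Antidominant characters generate the character lattice, so $H$ is integral. Let $\alpha$ be a positive root. Since $\alpha^\vee$ is indivisible, we can choose $\eta$ with $\langle\eta,\alpha^\vee\rangle\neq0$ in $\kappa$. Then $X_{-\alpha}X_\alpha e_\eta\neq0$. Applying the operator to $e_\eta$ and to $X_\alpha e_\eta$ shows that $\xi^{\langle\alpha,\mu\rangle}y_\alpha$ and $y_{-\alpha}$ are integral. So the tangent space has dimension at most $\sum_{\alpha>0}\langle\alpha,\mu\rangle$, which is the dimension of the orbit.

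If $\mu$ is minuscule, the orbit is smooth and projective over $\fS_E[1/u]$. Its closed immersion into $M^\Rep[1/u]$ is an isomorphism on all fibers, hence an isomorphism.
\end{proof}

\subsection{Comparison with the Pappas--Zhu local model}
The following is a variant of Louren\c{c}o's flatness theorem over two-dimensional bases \cite{Lou23}. We include a proof for our class of groups.

\begin{proposition}\label{prop:flat}
In case \textup{(II)}, assume that $G_\der$ is simply connected. Then $M$ is flat over $\fS_E$, and $M\otimes O_E=M^\loc$.
\end{proposition}

\begin{proof}
We may pass to the completed maximal unramified extension of $F$. Then we can take $\tilde\fS=\fo\pot w$ with $w$ a root of $u$. Let $\cT\subset\cG$ be the standard model of the maximal torus. Each cocharacter $\nu$ of this torus gives a homomorphism $\Nm\circ\,\nu\colon\Res_{\tilde\fS/\fS}\Gm\to\cT$. By \cite[Theorems~9.1 and~9.3]{PZ13}, the special fiber $\mathcal A$ of $M^\loc$ is reduced and is the union of the closures of the $L^+\cG$-orbits of the points $\Nm\nu(w)$, for $\nu$ in the class $\mu$.

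The projective scheme $M$ is flat over the punctured spectrum $U$ of $\fS_E$, which is a Dedekind scheme. Over $\fS'[1/p]$, it is the base change of a Schubert variety over $\mathbb Q$, so its fiber over $E$ is the Schubert variety. Thus its fibers over $U$ have the Hilbert polynomial of $\mathcal A$. Let $\Sigma$ be the closure of the resulting section over $U$ in the Hilbert scheme of $M$.

Let $x\in\Sigma$ be a closed point. Choose a discrete valuation ring $V\supset\tilde\fS$, with residue field $\kappa$, and a dominant $\fS_E$-morphism $\Spec V\to\Sigma$ centered at $x$. The pullback $Y$ of the universal family is the flat closure of the Schubert variety over $V$. So it is $L^+\cG$-stable. It contains the sections $\Nm\nu(w-\bar w)$, whose generic points are the $\xi^\nu$. Hence $Y_\kappa\supset\mathcal A_\kappa$. The Hilbert polynomials agree, so equality holds and $x=[\mathcal A]$.

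Thus $\Sigma\to\Spec\fS_E$ is finite and birational, hence an isomorphism. The universal family over $\Sigma$ is a flat closed subscheme of $M$ with the same generic fiber, so it equals $M$.
\end{proof}

\section{Arcs in monoids}\label{sec:arcs}

\subsection{Reflex characters}
A reflex character is a character $\delta$ of $\cG_{\fS_E}$ with $\underline\mu_{\max}(\delta)=(1,0,\ldots,0)$. Equivalently, it is a homomorphism $\cG\to\cT_E:=\Res_{\fS_E/\fS}\Gm$ that carries $\mu$ to $\mu_E=(1,0,\ldots,0)$. The scheme $M_{\cT_E,\mu_E}$ is the section given by $\xi_E$. So $(\cG\times\cT_E,\mu\times\mu_E)$ always has a reflex character and the same local model as $(\cG,\mu)$.

In Sections \ref{sec:arcs}--\ref{sec:abelian}, we fix a reflex character $\delta$. The conditions for $\delta^{\pm1}$ say that
\begin{equation}\label{eq:delta}
\delta(g)\in\xi_E D(R)^\times .
\end{equation}
For a function $m\colon\Gamma_E\backslash\Gamma\to\mathbb Z$, define a character of $\cG_{\tilde\fS}$ by
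\begin{equation}\label{eq:twist}
\delta^m=\prod_{\gamma\in\Gamma_E\backslash\Gamma}\bigl({}^{\gamma^{-1}}\delta\bigr)^{m(\gamma)},\qquad\text{so that}\quad\langle{}^\sigma(\delta^m),\mu\rangle=m(\sigma)\quad\text{for all }\sigma\in\Gamma .
\end{equation}
A $\Gamma_E$-invariant tuple $\underline m$ is the same as a $\Gamma_E$-biinvariant function on $\Gamma$. In this case, $\delta^{\underline m}$ is defined over $\fS_E$, and \eqref{eq:delta} implies
\begin{equation}\label{eq:deltam}
\delta^{\underline m}(g)\in\underline\xi^{\underline m}D(R)^\times .
\end{equation}
Indeed, $\delta^{\underline m}$ factors through $\cT_E$, and \eqref{eq:delta} says that $g$ maps to $M_{\cT_E,\mu_E}\subset M^\Rep_{\cT_E,\mu_E}$.

\begin{proposition}\label{prop:monoid}
There is a representation $(\rho,\Lambda)$ of $\cG$ over $\fS$ with non-negative $\mu$-weights, containing $(\delta,\fS_E)$ as a direct summand, with the following properties.
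\begin{enumerate}
\item The ring $\fS[\cG]$ is generated by the entries of $\rho$ and by $(\Nm\delta)^{-1}$.
\item A point $g\in L\cG(R)$ lies over $M^\Rep$ if and only if $\rho(g)$ is integral and \eqref{eq:delta} holds.
\end{enumerate}
\end{proposition}

\begin{proof}
For a representation $\cV$ over $\fS_E$, put $\cV'=\cV^\vee\otimes\delta^{\underline\mu_{\max}(\cV)}$ and regard it as a representation over $\fS$. Its $\mu$-weights are non-negative. Given \eqref{eq:delta}, the condition for $\cV$ says that $g$ acts integrally on $\cV'$, by \eqref{eq:deltam}.

Choose a finite set $J$ with $M^J=M^\Rep$. Choose a representation $\cV_0$ over $\fS$ whose entries generate $\fS[\cG]$. The character $\Nm\delta$ has weight $1$, so
\[
\Lambda=\delta\oplus\bigl(\cV_0\otimes(\Nm\delta)^a\bigr)\oplus\bigoplus_{\cV\in J}\cV'
\]
has non-negative weights for large $a$. It satisfies (1) and the ``if'' part of (2). The ``only if'' part follows from the conditions for $\Lambda^\vee$ and $\delta^{\pm1}$.
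\end{proof}

\subsection{Equations}
Fix a basis of $\Lambda$, and let $\Phi_1,\ldots,\Phi_r$ generate the kernel of $\fS[\End\Lambda]\to\fS[\cG]$. Let $B$ be the polynomial $\fS_E$-algebra in the entries of matrices $x_0,x_1,\ldots$. Put $x=\sum_jx_j\xi^j$, and expand
\[
\Phi_i(x)=\sum_j\Phi_{ij}\xi^j\in B\pot\xi .
\]
Let $\delta(x)\in D(B)$ be the component of $x(1)$ in the summand $\fS_E\subset\Lambda$, where $1\in\fS_E$. Define $z,z'\in B$ by
\[
\delta(x)\equiv z+z'\xi_E\pmod{\xi_E^2},
\]
and let $y\in B$ be the coefficient of $\xi$ in $\Nm\delta(x)$. Let $\fa\subset B$ be the ideal generated by $z$ and all $\Phi_{ij}$.

\begin{corollary}\label{cor:equations}
The map $g\mapsto\rho(g)$ identifies the preimage $\tilde M^\Rep\subset L\cG$ of $M^\Rep$ with $\Spec\,(B/\fa)[1/y]$. The function $z'$ is invertible on it.
\end{corollary}

\begin{proof}
By \eqref{eq:xi}, we have $\delta(x)\in\xi_ED(R)^\times$ if and only if $z=0$ and $y$ is a unit. In that case $z'$ is a unit and $\Nm\delta(x)$ is invertible in $R\rpot\xi$. By Proposition~\ref{prop:monoid}(1), the equations $\Phi_i(x)=0$ then say that $x=\rho(g)$ for a unique $g\in L\cG(R)$. Now use Proposition~\ref{prop:monoid}(2).
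\end{proof}

The map $\tilde M^\Rep\to M^\Rep$ is an $L^+\cG$-torsor, hence faithfully flat. Since $M^\Rep$ is noetherian, the preimage of any closed subscheme is defined by finitely many elements of $B$.

\section{Flatness after restriction of scalars}

\subsection{The restricted datum}
Let $n$ be prime to $p$. Put $\fS_n=\fo\pot{u^n}$ and $\cG_n=\Res_{\fS/\fS_n}\cG$. Enlarge $\tilde K$ so that it is Galois over the fraction field $K_n$ of $\fS_n$. Then
\[
\cG_n\otimes\fS'=\prod_\sigma{}^\sigma\cG,
\]
where $\sigma$ runs through the $\fS_n$-embeddings $\fS\to\fS'$. Let $\mu_n$ be $\mu$ on the factor $\sigma=\mathrm{id}$ and trivial on the others. Since $\mu\neq0$, the reflex field of $\mu_n$ is again $K_E$. So $(\cG_n,\mu_n)$ is a datum over $\fS_n$ with the same ring $\fS_E$. Composing $\delta$ with the counit $\cG_n\otimes\fS_E\to\cG\otimes\fS_E$ gives a reflex character $\delta_n$.

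Let $R$ be $\bar v$-adically complete, and put $\xi_n=u^n-\bar u^n$. Then $R\pot\xi=R\pot u$, the ring $D(R)$ equals $R\pot v$ for both data, and
\[
L\cG(R)=\cG(R\pot u[1/\xi])\subset\cG(R\pot u[1/\xi_n])=L\cG_n(R),\qquad L^+\cG(R)=L^+\cG_n(R).
\]
Moreover, $\delta_n(g)=\delta(g)$. The inclusion is an equality if $\bar v$ is nilpotent. We denote by a hat the restriction of a functor to rings in which $\bar v$ is nilpotent. Thus $\widehat\Gr_\cG=\widehat\Gr_{\cG_n}$.

Let $\gamma$ be the universal point of $\cG_n$. Write $\rho(\gamma)=\sum_{i<n}\gamma_iu^i$, with matrices $\gamma_i$ over $\fS_n[\cG_n]$.

\begin{definition}
For $N\geq1$, let $\cP_N\subset\fS_n[\cG_n]$ be the module of those functions that are polynomials of degree at most $N$ in the entries of the $\gamma_i$, with coefficients in $K_n$.
\end{definition}

The entries of the $\gamma_i$ span the matrix coefficients of $\Lambda$, viewed as a representation of $\cG_n$. By Lemma~\ref{lem:lattices}, $\cP_N$ is a representation of $\cG_n$ under right translation. Its $\mu_n$-weights are non-negative, and it contains the constants. So the condition for $\cP_N^\vee$ says that
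\begin{equation}\label{eq:P}
f(g)\text{ is integral for all }f\in\cP_N .
\end{equation}

\begin{theorem}\label{thm:res}
Let $(\cG,\mu)$ be any datum with a reflex character. Let $n$ be sufficiently large and prime to $p$, and let $N$ be sufficiently large in terms of $n$. Then, for $J=\{\delta_n,\delta_n^{-1},\cP_N^\vee\}$, one has
\[
\widehat M^\fl_{\cG,\mu}=\widehat M^\Rep_{\cG_n,\mu_n}=\widehat M^J_{\cG_n,\mu_n}.
\]
\end{theorem}

\subsection{Proof of flatness}

\begin{lemma}\label{lem:chain}
For all $n$ and $N$, one has $\widehat M^\fl_{\cG,\mu}\subset\widehat M^\Rep_{\cG_n,\mu_n}\subset\widehat M^J_{\cG_n,\mu_n}\subset\widehat M^\Rep_{\cG,\mu}$.
\end{lemma}

\begin{proof}
The middle inclusion is clear. The last one follows from \eqref{eq:P} and Proposition~\ref{prop:monoid}(2).

For the first, take an affine \'etale cover of $M^\fl$ on which the $L^+\cG$-torsor is trivial, and complete it $\bar v$-adically. This gives a complete ring $R$ without $\bar v$-torsion and a point $g\in\tilde M^\Rep(R)$. We must show that $g\in L\cG_n(R)$ lies over $M^\Rep_{\cG_n,\mu_n}$. This is a closed condition, so we may check it after the injective base change $R\to R'=R\otimes_{\fS_E}\fS'$.

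Over $R'$, the ring $\fS\otimes_{\fS_n}R'\pot{\xi_n}$ is $\prod_\sigma R'\pot{u-\overline{\sigma u}}$. For $\sigma\neq\mathrm{id}$, the element $\xi$ is a unit in the factor $\sigma$, so this component of $g$ is integral. In the factor $\sigma=\mathrm{id}$, the quotient $\xi_n/\xi$ is a unit, and the component is the image of $g$ in $L\cG(R')$. For a representation $W$ of $\prod_\sigma{}^\sigma\cG$, the maximal $\mu_n$-weight is the maximal $\mu$-weight of its restriction to the factor $\sigma=\mathrm{id}$. The claim now follows from Lemma~\ref{lem:away}, applied to both data.
\end{proof}

By flatness, the preimage of $M^\fl$ in $\tilde M^\Rep$ is defined by the $\bar v$-power torsion of $(B/\fa)[1/y]$. Choose finitely many generators $P\in B$ of this ideal. After multiplying them by powers of $y$, we find integers $c,j_0$ such that each $P$ involves only $x_0,\ldots,x_{j_0}$ and satisfies a relation
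\begin{equation}\label{eq:relation}
\bar v^cP=bz+\sum_{i}\sum_{j\leq j_0}b_{ij}\Phi_{ij},\qquad b,b_{ij}\in B .
\end{equation}
These choices do not depend on $n$. From now on, assume that $n>c+j_0$.

Let $A=\fS_E\otimes_{\fS_n}\fS_n[\cG_n]$, with structure map $a\mapsto\bar a$ from $\fS_E$. Let $C\subset A$ be the $\fS_E$-subalgebra generated by the entries of the $\gamma_i$. Define a homomorphism of $\fS_E$-algebras $\theta\colon B\to C$ by
\[
x\longmapsto\hat\gamma:=\sum_{i<n}\gamma_i(\bar u+\xi)^i .
\]
The constant term of $\hat\gamma$ is the matrix of the image of $\gamma$ under the counit. Hence $\theta(z)=\delta_n$, which is a unit in $A$.

\begin{lemma}\label{lem:key}
For large $N$, each generator $P$ satisfies $\theta(P)=\delta_nf+\bar vh$ for some $f\in\fS_E\otimes_{\fS_n}\cP_N$ and $h\in C$.
\end{lemma}

\begin{proof}
We have $\xi_n=(\bar u+\xi)^n-\bar u^n$. By Weierstrass division, $\fS_E\pot\xi/\xi_n=\fS_E\otimes_{\fS_n}\fS$ as $\fS$-algebras. The element $\Phi_i(\hat\gamma)$ can be formed in $C\otimes_{\fS_E}\fS_E\pot\xi$. Its class modulo $\xi_n$ lies in $C\otimes_{\fS_n}\fS\subset A\otimes_{\fS_n}\fS$, and equals $\Phi_i(\rho(\gamma))=0$. Thus $\Phi_i(\hat\gamma)\in\xi_nC\pot\xi$.

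The coefficient of $\xi^j$ in $\xi_n$ is divisible by $\bar u^{n-j}$. Therefore
\[
\theta(\Phi_{ij})\in\bar u^{n-j_0}C\subset\bar v^{c+1}C\qquad\text{for }j\leq j_0 .
\]
So \eqref{eq:relation} gives $\bar v^c\theta(P)=\delta_n\theta(b)+\bar v^{c+1}h$ with $h\in C$. Put
\[
f=\delta_n^{-1}\bigl(\theta(P)-\bar vh\bigr)\in A.
\]
Then $\bar v^cf=\theta(b)\in C$, so $f$ is a polynomial in the entries of the $\gamma_i$ with coefficients in $K_E$. Expanding $f$ in a basis of $\fS_E$ over $\fS_n$ shows that $f\in\fS_E\otimes_{\fS_n}\cP_N$ for large $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
First let $\bar v=0$ in $R$, and let $g\in L\cG_n(R)$ satisfy the conditions for $J$. By Lemma~\ref{lem:chain}, $g\in\tilde M^\Rep(R)$. Evaluation at $g$ is a homomorphism
\[
\mathrm{ev}\colon A\longrightarrow\fS_E\otimes_{\fS_n}R\rpot{u^n}=R\rpot v .
\]
Note that it sends $\bar v\in A$ to the variable $v$. By \eqref{eq:P}, it maps $C$ and $\fS_E\otimes\cP_N$ into $R\pot v$. By \eqref{eq:delta}, it maps $\delta_n$ into $vR\pot v$. Lemma~\ref{lem:key} therefore shows that the composite
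\[
B\xrightarrow{\ \theta\ }C\xrightarrow{\ \mathrm{ev}\ }R\pot v\xrightarrow{\ v\mapsto0\ }R
\]
kills every $P$. This composite is $\fS_E$-linear because $\bar v=0$ in $R$. It sends $x$ to a matrix congruent to $\rho(g)$ modulo $\xi^n$. As $n>j_0$, we get $P(\rho(g))=0$. So $g$ lies over $M^\fl$.

Now fix $a\geq1$. Let $Y$ be the reduction of $M^J_{\cG_n,\mu_n}$ modulo $\bar v^a$, and let $\mathcal J\subset\mathcal O_Y$ be the ideal of the reduction of $M^\fl$. We have just shown that $\mathcal J\subset\bar v\mathcal O_Y$. If $\bar v\phi\in\mathcal J$, then $\phi\in\mathcal J+\bar v^{a-1}\mathcal O_Y$, because $M^\fl$ has no $\bar v$-torsion. Hence $\mathcal J=\bar v\mathcal J$, and so $\mathcal J=0$. Lemma~\ref{lem:chain} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In case (I), the scheme $M^\Rep_{\cG_n,\mu_n}$ is of finite type over $O_E$, and its $\pi$-adic completion is flat by Theorem~\ref{thm:res}. So it is flat. Assume that $G_\der$ is simply connected. By Lemma~\ref{lem:fibers}, the reduced subschemes of $M^\Rep_{\cG_n,\mu_n}$ and $M^\fl_{\cG,\mu}$ are the respective local models. Their completions agree, since completion preserves reducedness of excellent schemes.

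Part (2) follows from Theorem~\ref{thm:res}, Lemma~\ref{lem:fibers}, and Proposition~\ref{prop:flat}.
\end{proof}

\section{Representations of jet groups}\label{sec:jets}

For $l\geq1$, the \emph{jet group} $L^+_l\cG\colon R\mapsto\cG(R\pot\xi/\xi^l)$ is a smooth affine $\fS_E$-group scheme with connected generic fiber. Let $A_l$ be its coordinate ring. For $g\in L\cG(R)$, the Taylor expansion $g(\xi+\eta)$ modulo $\eta^l$ is a point of $L_l^+\cG$ with values in $D(R)[1/\xi]$. It defines a homomorphism
\[
\mathrm{ev}\colon A_l\longrightarrow D(R)[1/\xi],
\]
which is $\fS_E$-linear for the first tensor factor. In this way $g$ acts on $\cQ\otimes D(R)[1/\xi]$, for every representation $\cQ$ of $L^+_l\cG$. The inclusion $g\cdot\cQ\subset\cQ$ means that this action is integral, and it is a closed condition on $\Gr_\cG$. For $l=1$ we recover ordinary representations.

Let $\theta_l\colon B\to A_l$ send $x_j$ to the $j$-th coefficient of $\rho$ at the universal point if $j<l$, and to $0$ otherwise. Then $\theta_l(z)=\delta$ is a unit, and $\theta_l(\Phi_{ij})=0$ for $j<l$. For $j<l$, the matrix $\mathrm{ev}(\theta_l(x_j))$ is the $j$-th divided derivative of $\rho(g)$.

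Let $W_i\subset A_l\otimes K_E$ be the span of the images of the monomials of degree at most $i$. Let $\overline W_N$ be the space of $f\in A_l\otimes K_E$ such that $fZ^N$ is integral over the graded algebra $\bigoplus_iW_iZ^i$. By Proposition~\ref{prop:monoid}(1), this algebra has the same fraction field as $A_l[Z]$. So $\overline W_N$ is finite-dimensional, by finiteness of normalization. It is stable under left and right translation, since integral closure commutes with smooth base change. By Lemma~\ref{lem:lattices},
\[
\cQ_{l,N}:=\overline W_N\cap A_l
\]
is a representation of $L_l^+\cG$, and $g\cdot\cQ_{l,N}\subset\cQ_{l,N}$ if and only if $\mathrm{ev}(\cQ_{l,N})\subset D(R)$.

The next lemma recenters an arc at the zero of $\delta$.

\begin{lemma}\label{lem:translate}
Let $P\in B$, $s\in\fS_E$, and $a\geq1$ satisfy $\bar sP^a\in\fa$. Then there are $Q\in B$ and $c\geq0$ such that
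\[
Q\equiv(z')^cP\pmod\fa,\qquad \bar s^aQ^a\in(z^a)+(\Phi_{ij})_{i,j}.
\]
\end{lemma}

\begin{proof}
Let $B'=B[1/z']/(z^a,\Phi_{ij})$. By \eqref{eq:xi}, we can expand $\delta(x)$ as a power series $z+z'\xi_E+\cdots$. In $B'$, the element $z$ is nilpotent and $z'$ is a unit, so this series has a root $\epsilon\in zB'$. Put $\epsilon'=u(\bar v+\epsilon)-\bar u\in zB'$, where $u$ is regarded as a power series in $v$. Taylor expansion defines a ring homomorphism
\[
t\colon B\to B',\qquad \bar v\mapsto\bar v+\epsilon,\qquad x(\xi)\mapsto x(\xi+\epsilon').
\]
It is congruent to the natural map modulo $z$.

The substitution $\xi\mapsto\xi+\epsilon'$ carries the $\fS$-algebra structure $u\mapsto\bar u+\xi$ on $B'\pot\xi$ to the structure $u\mapsto t(\bar u)+\xi$. Hence $t(\Phi_{ij})=0$. The element $t(z)$ is the value of $\delta(x)$ at $\xi_E=\epsilon$, which is zero. So $t(\fa)=0$, and $t(\bar s)t(P)^a=0$. Since $(t(\bar s)-\bar s)^a=0$, the element $t(\bar s)$ divides $\bar s^a$. Thus $\bar s^at(P)^a=0$, while $t(P)\equiv P$ modulo $z$. Lift $t(P)$ to $B[1/z']$, and multiply by a large power of $z'$ to obtain $Q$.
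\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jets}]
Let $M'\subset\Gr_\cG$ be defined by \eqref{eq:delta} and $g\cdot\cQ_{l,N}\subset\cQ_{l,N}$, with $N\geq1$. By Proposition~\ref{prop:flat}, it suffices to show that $M'=M$ for suitable $l$ and $N$. Proposition~\ref{prop:monoid}(2) gives $M'\subset M^\Rep$.

Let $g\in L\cG(R)$ lie over a geometric generic point of $M$. Then $\rho(g)$ and its divided derivatives are integral. The ring $D(R)$ is a $K_E$-algebra and a product of discrete valuation rings. Hence $\mathrm{ev}(\overline W_N)\subset D(R)$. Since $M$ is an integral scheme, $M\subset M'$.

By Lemma~\ref{lem:fibers}, the ideal of $M$ in $M^\Rep$ is nilpotent over $K_E$. So the preimage of $M$ in $\tilde M^\Rep$ is defined by finitely many $P\in B$ with $\bar sP^a\in\fa$, for some $s\neq0$ and $a\geq1$. As $z'$ is invertible on $\tilde M^\Rep$, this preimage is also defined by the corresponding elements $Q$ from Lemma~\ref{lem:translate}.

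Take $l$ larger than every index $j$ occurring in the $Q$ and in relations expressing $\bar s^aQ^a\in(z^a,\Phi_{ij})$. Then $f=\delta^{-1}\theta_l(Q)\in A_l$ satisfies $\bar s^af^a\in\theta_l(B)$. Hence $f\in\cQ_{l,N}$ for large $N$.

Let $g\in L\cG(R)$ lie over $M'$. Then
\[
\mathrm{ev}(\theta_l(Q))=\delta(g)\,\mathrm{ev}(f)\in\xi_ED(R).
\]
Modulo $\xi_E$, the two maps from $\fS_E$ to $D(R)$ agree, and the $j$-th divided derivative of $\rho(g)$ becomes its $j$-th coefficient. Thus $Q(\rho(g))=0$, and $g$ lies over $M$.
\end{proof}

\section{Local models of abelian type}\label{sec:abelian}

In this section we work under the hypotheses of Theorem~\ref{thm:abelian}. We take $\mu$ dominant and write $w_0$ for the longest element of the absolute Weyl group.

\begin{condition}\label{cond:abelian}
There is a Galois-stable set $\Omega$ of minuscule fundamental weights of $G_\der$, meeting every component of the absolute Dynkin diagram, such that:
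\begin{enumerate}
\item $\langle\omega-w_0\omega,\mu\rangle\leq1$ for all $\omega\in\Omega$;
\item $\Omega$ and the roots generate a subgroup of the weight lattice of index prime to $p$.
\end{enumerate}
\end{condition}

For the types in Deligne's classification \cite[Section~2.3]{Del79}, take the two extreme weights in type $A$, the spin weights in types $B$ and $D^{\mathbb R}$, and the standard weight in types $C$ and $D^{\mathbb H}$. On each simple factor, the index in (2) is $2$ in type $D^{\mathbb H}$ and $1$ otherwise. So $p=2$ is allowed in the absence of factors of type $D^{\mathbb H}$.

\subsection{Minuscule lattices}
The use of minuscule lattice chains to embed local models in Grassmannians follows Kisin--Pappas \cite{KP18}.

\begin{proposition}\label{prop:hodge}
There is a representation $\Lambda_1$ of $\cG$ over $\fS$, with set of $\mu$-weights $\{0,1\}$, such that $\Gr_\cG\otimes\bar k\to\Gr_{\GL(\Lambda_1)}\otimes\bar k$ is injective on $\bar k$-points and on tangent spaces.
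\end{proposition}

\begin{proof}
We may take $\tilde\fS=\tilde\fo\pot w$, with $\tilde\fo/\fo$ finite \'etale and $w$ a tame root of $u$. Let $H$ be the split form of $G$ over $\tilde\fo$, with maximal torus $T$. We recall the structure of tame parahoric group schemes; see \cite[Section~4]{PZ13} and \cite[Section~7]{PR08}. After enlarging $\tilde\fo$, there are a point $a\in X_*(T)_{\mathbb R}$ and a smooth affine $\tilde\fS$-model $\cH$ of $H_{\fS'}\simeq\cG_{\fS'}$ with the following properties. Its fibers are connected. Its big cell is formed from $T$ and the root groups rescaled by $w^{\lceil-\alpha(a)\rceil}$. Over $\tilde\fo\pot u$, the group $\cG$ is the neutral component of the inertia invariants in the Weil restriction of $\cH$. In particular, there is an immersion $\cG\to\Res_{\tilde\fS/\fS}\cH$.

Choose a finite set of characters of $T$ consisting of $0$, generators of $X^*(H)$, and lifts of the elements of $\Omega$. Let $V_\chi$ be the minuscule $H$-modules with these highest weights. Twist each $V_\chi$ by the character $\delta^m$ of \eqref{eq:twist}, where $-m(\sigma)$ is the smallest $\mu$-weight of ${}^\sigma V_\chi$. Let $V$ be the direct sum of these twists and of all conjugates of $\delta$. By Condition~\ref{cond:abelian}, all Galois conjugates of $V$ have $\mu$-weights in $\{0,1\}$, and the weights of $V$ generate a subgroup of $X^*(T)$ of index prime to $p$. Both $\mu$-weights occur.

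Each summand of $V$ has a weight basis $(e_\eta)$ in which $X_\alpha e_\eta=\pm e_{\eta+\alpha}$ if $\langle\eta,\alpha^\vee\rangle=-1$, and $X_\alpha e_\eta=0$ otherwise. For $b\in\mathbb R$, put
\[
V_b=\bigoplus_\eta w^{\lceil b-\eta(a)\rceil}\tilde\fS e_\eta .
\]
This lattice is stable under the big cell of $\cH$. The union of the big cell and $\cH[1/w]$ has complement of codimension at least $2$, so $\cH$ acts on $V_b$. Let $\Lambda_1$ be the direct sum of the $V_b$ over the finitely many numbers $b=\eta(a)$, regarded as an $\fS$-module.

For each root $\alpha$, there is a weight $\eta$ with $\langle\eta,\alpha^\vee\rangle=-1$. Then $w^{\lceil-\alpha(a)\rceil}X_\alpha$ maps the basis vector $e_\eta$ of $V_{\eta(a)}$ to a basis vector, up to sign. So, at the closed point, the $T$-stable kernel of $\Lie\cH\to\End\Lambda_1$ lies in $\Lie T$. It vanishes because the weights span $X^*(T)\otimes\mathbb F_p$. It follows that $\Lie\cG\to\End_\fS\Lambda_1$ is split injective. This gives injectivity on the tangent space at the base point, and hence at all points by translation.

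Finally, let $\mathsf K\subset\cG(\bar k\rpot u)$ be the stabilizer of $\Lambda_1\otimes\bar k\pot u$. It is bounded, because the representation has finite kernel. So its image under the Kottwitz homomorphism is finite, and thus trivial in the torsion-free group $\pi_1(G)_I$. Since $\mathsf K$ contains an Iwahori subgroup, it is parahoric \cite{HR08}. Let $\cG'$ be its parahoric group scheme. The representation extends to $\cG'$ by \cite[1.7.6]{BT84}. Hence $\cG_{\bar k\pot u}\to\cG'$ is injective on the Lie algebras of the special fibers. It is therefore \'etale, and it is surjective on special fibers because these are connected. Hensel's lemma gives $\mathsf K=\cG(\bar k\pot u)$.
\end{proof}

\subsection{Proof of the moduli description}
Over $\tilde K$, let $V^0\subset\Lambda_1\otimes\tilde K$ be the weight-zero space of a representative of $\mu$. Let $d$ be its dimension and $d'$ its codimension. Let
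\[
\cI_N\subset\Sym^N\bigl(\wedge^d\Lambda_1^\vee\bigr)\otimes\fS_E
\]
be the largest subrepresentation on which $\mu$ has only negative weights, and put
\begin{equation}\label{eq:five}
J=\{\Lambda_1,\ \Lambda_1^\vee,\ \det\Lambda_1,\ \det\Lambda_1^\vee,\ \cI_N\}.
\end{equation}
We omit $\cI_N$ if it is zero. Its condition plays the role of the spin conditions of \cite{PR09,Smi15}.

The weights of $\mu$ on $\Sym^N(\wedge^d\Lambda_1^\vee)$ are non-positive. The weight-zero space is a line, and the projection to it is evaluation at $\wedge^dV^0$. So $\cI_N$ consists of the forms vanishing on the orbit of the line $\wedge^dV^0$. In particular, $\cI_N$ is saturated, hence free, and
\begin{equation}\label{eq:IN}
\underline\mu_{\max}(\cI_N)\leq(-1,0,\ldots,0).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
Put $L=\Lambda_1\otimes R\pot\xi$. The first four conditions in \eqref{eq:five} say that $\xi L\subset gL\subset L$ and $\det g\in\xi^{d'}R\pot\xi^\times$. Then $\cF=gL/\xi L$ is a direct summand of rank $d$ of $\Lambda_1\otimes R$. This defines a morphism $\phi$ from $M^J$ to the Grassmannian of $d$-planes.

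The ind-scheme $M^J$ is an increasing union of projective $\fS_E$-schemes containing $M$. On each of them, $\phi$ is a closed immersion on the closed fiber, by Proposition~\ref{prop:hodge}. So $\phi$ is a closed immersion on each of them. It remains to show that $\phi$ factors through $\phi(M)$.

In the Pl\"ucker embedding, $\phi(M)$ is the closure of the orbit of $\wedge^dV^0$. So $\cI_N$ is the degree $N$ part of its homogeneous ideal. We take $N$ so large that $\cI_N$ generates the ideal sheaf.

Let $g$ lie over $M^J$, and let $P\in\cI_N$. By \eqref{eq:IN}, the condition for $\cI_N$ gives
\[
P\circ\wedge^dg=g^{-1}\cdot P\equiv0\pmod{\xi_E}.
\]
Modulo $\xi_E$, the endomorphism $g$ has image $\cF$, so $\wedge^dg$ has image $\wedge^d\cF$. Thus $P$ vanishes on $\wedge^d\cF$, and $\cF\in\phi(M)(R)$. We conclude that $M\subset M^\Rep\subset M^J=M$. Proposition~\ref{prop:flat} finishes the proof.
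\end{proof}

\section{Counterexamples}

The tangent vectors in this section are adapted from those found by Besson--Hong--Yu \cite{BHY1} for spherical Schubert varieties over $\mathbb C$. We check that they satisfy the conditions for all representations of the integral model.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $H$ be a split reductive group whose derived group is simply connected of type $E_6$ or $E_7$, and which has a non-central dominant minuscule cocharacter $\nu$. Put
\[
v^2=u,\qquad\cG=\Res_{\fo\pot v/\fS}H,\qquad\mu=(\nu,-\nu).
\]
Thus $G=\Res_{F(\sqrt\pi)/F}H$ is tamely ramified, and $\pi_1(G)_I=\pi_1(H)$ is torsion-free. The class of $\nu$ in $\pi_1(H)$ is non-zero, so $\nu$ and $-\nu$ are not conjugate. Hence $\fS_E=\fo\pot v$.

Let $R=k[\epsilon]/\epsilon^2$, and let $X\in\Lie H$ be a root vector. Using the diagonal $H\subset\cG$, put
\[
g=1+\epsilon u^{-1}X\in L\cG(R).
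\]

We first show that $g$ lies over $M^\Rep$. Let $(\rho,\cV)$ be a representation of $\cG_{\fS_E}$ with $\underline\mu_{\max}(\cV)=(m_1,m_2)$. We need $v^{m_1+m_2}(1-\epsilon v^{-2}d\rho(X))$ to be integral. If $(\chi_1,\chi_2)$ is a dominant weight of $\cV$, then $(\chi_2,\chi_1)$ is a weight of its conjugate. Hence
\[
m_1+m_2\geq\langle\chi_1+\chi_2,\ \nu-w_0\nu\rangle .
\]
The coefficients of $\nu-w_0\nu$ in the simple coroots are $(2,2,3,4,3,2)$ in type $E_6$, and $(2,3,4,6,5,4,3)$ in type $E_7$. So $m_1+m_2\geq0$. Moreover, $m_1+m_2\geq2$ unless all weights of $\cV$ are orthogonal to all coroots, in which case $d\rho(X)=0$. This proves the claim.

Next we show that $g$ does not lie over $M$. For any $\fS_E$-algebra $R'$, the ring $D(R')$ is the completion of $R'[v]$ along $\xi=v^2-\bar u$, and $L\cG(R')=H(D(R')[1/\xi])$. Let $\partial=\partial/\partial v$. The condition
\begin{equation}\label{eq:log}
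\xi\cdot g^{-1}\partial g\in\Lie H\otimes D(R')
\end{equation}
is closed and invariant under right multiplication by $L^+\cG$. On the geometric generic fiber of $M$, both components of $g$ can be taken of the form $h\xi^{\pm\nu}$ with $h$ integral. For such an element,
\[
g^{-1}\partial g=\mathrm{Ad}(\xi^{\mp\nu})(h^{-1}\partial h)\pm d\nu(1)\,\xi^{-1}\partial\xi .
\]
This has at most a simple pole, because $\nu$ is minuscule. So \eqref{eq:log} holds on $M$. For our point, however, $\xi\cdot g^{-1}\partial g=-2\epsilon v^{-1}X$, which is not integral since $p>2$.

Thus $M^\Rep\otimes O_E\neq M^\loc$. The two schemes have the same generic fiber by Lemma~\ref{lem:fibers}, so the first is not flat.
\end{proof}

\begin{remark}
Flatness in Theorem~\ref{thm:main}(1) cannot be improved to reducedness. Let $G$ be split of type $E_8$, let $\mu$ be the coroot of the highest root, and let $p>2$. All coefficients of $\mu$ in the simple coroots are at least $2$. So the point $1+\epsilon\xi^{-2}X$ of \cite{BHY1} lies in the generic fiber of $M^\Rep$. As above, $\xi^2g^{-1}\partial_\xi g$ is integral on the Schubert variety but not at this point. The same argument applies to $(\cG_n,\mu_n)$. In particular, ordinary representations cannot replace the jets in Theorem~\ref{thm:jets}.
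\end{remark}

\end{document}
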